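# On the higher terms of Vassiliev's spectral sequence for long knots

Claude

*Autonomous unpublished manuscript*

**Keywords.** Discriminant of the space of long knots, Hochschild complex, Sinha's cosimplicial model, décalage, chord diagrams, orientation of knots.

**Abstract.** Tourtchine described the first term of Vassiliev's spectral sequence for long knots in $\mathbb R^d$ by Hochschild complexes of operads. We identify all its terms and differentials. For every $d\ge3$ and every ring of coefficients, it is a regrading of Sinha's spectral sequence. We also prove that it is multiplicative. For $d=3$ we deduce, starting from a differential found by Marino and Salvatore, that modulo $2$ it degenerates at no finite term. For every odd prime $p$ we show that some chord diagram differs from its reverse modulo $p$. Consequently, degeneration modulo any one odd prime would force rational finite type invariants to detect the orientation of knots.

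## 0. Introduction

### 0.1. History of the subject

Vassiliev [V1] studies long knots in $\mathbb R^d$ through a simplicial resolution $\sigma$ of the set of singular curves. Its filtration $\sigma_1\subset\sigma_2\subset\dots$ by complexity gives a spectral sequence ${}^V\!E_r^{-i,q}$.

Tourtchine [T1] computed the dual of ${}^V\!E_1$ by a complex $CB_*D$ of bracket diagrams. His main theorem identifies its subcomplex $CBD$ with the normalized Hochschild complex of the Poisson or Gerstenhaber operad. For even $d$ it identifies $CB_*D$ with that of the Batalin–Vilkovisky operad. On the higher terms, [T1] states conjectures: rational degeneration (0.1.3), Vassiliev's homotopy splitting, which implies degeneration over every ring (0.1.4), and multiplicativity (2.3.5–6; compare [V3, §5.5]).

Sinha [S1, S2] realized these complexes by cosimplicial spaces of configurations. The model $K^\bullet$ for long knots has a cohomology spectral sequence ${}^S\!E_r^{-j,t}$. Its first term is dual to $CB_*D$, so ${}^V\!E_1\cong{}^S\!E_2$ [T2, Proposition 0.1]. Lambrechts, Turchin and Volić [LTV] proved rational degeneration for $d\ge4$. Boavida de Brito and Horel [BH] restricted the possible $p$-adic differentials on Sinha's side.

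The closest results to ours are the following two, both for $d=3$.

- Marino and Salvatore [MS] found by computer a nonzero differential in Sinha's sequence over $\mathbb F_2$. They record the equivalence of the two spectral sequences as a conjecture.
- Moriya [Mo] proved that over a field the two terms $E_\infty$ are isomorphic as abstract bigraded spaces. Hence Vassiliev's sequence degenerates at $E_1$ over $\mathbb Q$ and does not over $\mathbb F_2$.

A separate conjecture says that rational finite type invariants do not detect orientation. It is known for Jacobi diagrams with at most four loops [MO, Ku].

### 0.2. Contents. Main results

Section 1 proves the conjectured equivalence, at the level of filtered complexes.

**Theorem 1.5.1.** *For every $d\ge3$ and every commutative ring $\Bbbk$, Vassiliev's filtered complex is filtered quasi-isomorphic to $\{\operatorname{Tot}\tau_{\le i(d-1)}C^*(K^\bullet)\}_{i\ge0}$. For all $r\ge1$ there are isomorphisms*
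$${}^V\!E_r^{-i,\;id-j}\;\cong\;{}^S\!E_{r(d-1)+1}^{-j,\;i(d-1)}$$
*which carry $d_r$ to $d_{r(d-1)+1}$.* $\Box$

The idea is to resolve the discriminant directly in the infinite-dimensional space of curves. For knots with holes, Vassiliev's filtration then becomes the filtration by cohomological degree.

Section 2 proves the multiplicativity conjectures, from the first term on (Theorem 2.1.1). Sections 3 and 4 concern degeneration for $d=3$.

**Theorem 3.2.1.** *For $d=3$ and $\Bbbk=\mathbb F_2$, Vassiliev's differential $d_r$ is nonzero for infinitely many $r$.* $\Box$

**Theorem 4.2.1.** *Let $p$ be an odd prime and $n=3p^3-p^2-p-2$. Over $\mathbb F_p$, some diagram with $n$ chords is not equivalent to its reverse modulo the four-term and one-term relations.* $\Box$

**Corollary 4.3.2.** *If for $d=3$ Vassiliev's sequence degenerates at $E_1$ modulo some odd prime, even only on the diagonal, then a rational finite type invariant distinguishes some knot from its inverse.* $\Box$

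Only Theorem 3.2.1 depends on the computer calculation of [MS]. We do not decide degeneration in positive characteristic for $d\ge4$. For $d=3$ and odd $p$ we prove only that degeneration is incompatible with the orientation conjecture.

### 0.3. Acknowledgement of sources

Making holes in a knot is Goodwillie's method; see [S1]. Our cochains with supports follow Fulton and MacPherson [FM]. Décalage is due to Deligne [De], and filtering configuration spaces by homological degree is used in [ALV]. The universal example of Section 3.1 follows the method of Dwyer and Turner [Dw, Tu]. Section 4 uses the double extension of [MR] and, as in [MO], treats legs as variables on the edges of a tetrahedron. The connection between torsion and degeneration is mentioned in [T1, §2.8].

### 0.4. Notation

We write:

- $C^*$ for singular cochains over $\Bbbk$, and $\bar H_*$ for Borel–Moore homology;
- $\tau_{\le t}C$ for the subcomplex of elements of degree $<t$ and cocycles of degree $t$;
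- $\operatorname{Tot}$ for the normalized direct sum total complex of a simplicial cochain complex;
- $e$ for the direction of long knots at infinity.

## 1. Comparison of the spectral sequences of Vassiliev and Sinha

### 1.1. Configurations and families of curves

Let $\Psi=\{(s,t)\in\mathbb R^2:s\le t\}$. A $C^1$ curve $f:\mathbb R\to\mathbb R^d$ is *singular* at the zeros of the continuous map
$$\phi_f:\Psi\to\mathbb R^d,\qquad \phi_f(s,t)=\int_0^1 f'(s+u(t-s))\,du .$$

Regard a finite set $T\subset\Psi$ as a graph with vertices on $\mathbb R$, where $(t,t)$ is an asterisk at $t$. It generates an $(A,b)$-configuration in the sense of [V1, T1], of *complexity*
$$c(T)=\#\text{vertices}-\#\text{components}+\#\text{asterisks}.$$
Complexity is monotone and subadditive, and $T$ has at most $2c(T)$ vertices.

Complexity cannot increase in a limit. Indeed, suppose a component with $m$ vertices collapses to $m'$ vertices. At most $m-m'$ new asterisks appear, so its edges contribute at most $(m'-1)+(m-m')=m-1$.

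A *family* is a metrizable space $B$ with curves $f_b$, $b\in B$, satisfying two conditions:

- $f_b(t)$ and $f_b'(t)$ are jointly continuous;
- locally in $B$, the function $\langle f_b'(t),e\rangle$ exceeds a positive constant for all large $|t|$.

The singular pairs are then bounded, locally in $B$. A *morphism* of families is a continuous map preserving the curves.

**Definition 1.1.1.** A family is *$I$-ample* if $B=A\times Q$, where $A$ is a Banach affine space, $Q$ is a point or a segment, and the following holds for each $q\in Q$. The curve $f_{(a,q)}$ is affine in $a$, and for $c(T)\le I$ the equations $\phi_f|_T=0$ define a nonempty subspace of $A$ of codimension $d\,c(T)$. $\Box$

Vassiliev's generic polynomial spaces $\Gamma$ are $I$-ample when their dimension is large, and his spectral sequence is defined in this stable range ([V1]; see also [Mo, §2.3]). We shall work with
$$\mathcal K=\{\,te+g(t):\ g\in C^1,\ \ g(t),g'(t)\to0\text{ as }|t|\to\infty\,\},$$
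which is $I$-ample for every $I$. By Hermite interpolation it contains finite-dimensional $I$-ample subspaces, with $g$ equal to $\exp(-t^2)$ times a polynomial of bounded degree. By smoothing and cutting off, the knots in $\mathcal K$ form a space weakly equivalent to the usual space of long knots.

### 1.2. The resolved discriminant of a family

Fix $I$ and let $i\le I$. Identify $[-\infty,\infty]$ with $[0,1]$, so that $\Psi$ lies in a compact triangle $\bar\Psi$. Send each measure on $\bar\Psi$ to the vector in $\mathbb R^N$ of its moments up to a large degree. If the degree is large enough, this is injective on measures whose supports have complexity $\le I$.

Let $Y_i\subset\mathbb R^N$ be the set of nonnegative measures with finite support of complexity $\le i$. It is a closed semialgebraic cone. The mass is one of the coordinates, so by compactness the topology of $Y_i$ is the weak topology of measures.

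For a family $B$ and a closed set $U\subset\mathbb R$, put
$$\hat\sigma_i(B,U)=\{(b,y)\in B\times Y_i:\ \operatorname{supp}y\subset U^2,\ \ \phi_{f_b}|_{\operatorname{supp}y}=0\}.$$
This set is closed, because singular pairs are locally bounded. For a closed set $Z\subset B\times\mathbb R^N$, put
$$C(Z)=C^{*+N}\bigl(B\times\mathbb R^N,\ (B\times\mathbb R^N)\setminus Z\bigr),\qquad V_i(B,U)=C(\hat\sigma_i(B,U)).\tag{1.2.1}$$
The complex $V_i(B,U)$ increases with $i$ and $U$, and is contravariant in $B$.

If $B$ is an affine space of dimension $\omega$, Alexander duality gives $H^nC(Z)=\bar H_{\omega-n}(Z)$. The measures of mass one in $\hat\sigma_i(\Gamma,\mathbb R)$ form Vassiliev's $\sigma_i$, so $\hat\sigma_i\setminus\hat\sigma_0=\sigma_i\times(0,\infty)$. Thus $V_*(\Gamma,\mathbb R)$ is Vassiliev's filtered complex, with the unit added in filtration $0$.

Over a curve with no singular pair in $U^2$, the only measure is $0$. Restriction therefore maps $H^*V_i(B,U)$ to the cohomology of the set of such curves. This is the usual linking map.

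**Lemma 1.2.2.** *Let $Z\subset B\times\mathbb R^N$ and $Z'\subset B\times\mathbb R^{N'}$ be closed sets with finite closed filtrations. A proper filtered map $g:Z\to Z'$ over $B$ induces a morphism $C(Z)\to C(Z')$ in the filtered derived category. It is invertible if $g$ is an isomorphism of filtered spaces.* $\Box$

**Proof of Lemma 1.2.2:** Extend the $\mathbb R^{N'}$-component of $g$ to $B\times\mathbb R^N$ by Tietze's theorem. The associated shear carries $Z\times0$ onto the graph $G$ of $g$. By properness, $G$ lies inside a disc bundle $D=\{|y|\le\rho\}$ over $Z'$, where $\rho$ is a positive continuous function on $B\times\mathbb R^{N'}$. We obtain
$$C(Z)\simeq C(Z\times0)\cong C(G)\subset C(D)\simeq C(Z').$$
If $g$ is an isomorphism, then $G$ is a section of $D$, and the inclusion is a filtered quasi-isomorphism. $\Box$

In particular, the complexes (1.2.1) do not change when $I$ and $N$ are enlarged.

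### 1.3. Independence of the family

**Lemma 1.3.1.** *A morphism $B'\to B$ of $I$-ample families induces quasi-isomorphisms $V_i(B,U)\to V_i(B',U)$ for $i\le I$.* $\Box$

**Proof of Lemma 1.3.1:** It suffices to treat $V_i/V_{i-1}$. Let $X_i\subset Y_i$ consist of the measures whose support lies in $\Psi$ and has complexity exactly $i$. Let $X_i(U)$ be its part supported in $U^2$.

The set $X_i$ is open in $Y_i$. Indeed, let $y_n\to y\in X_i$. Along a subsequence the supports $T_n$ converge to some $T'\supset\operatorname{supp}y$, and $i\le c(T')\le c(T_n)\le i$. Hence $T'$ has the same vertices as $\operatorname{supp}y$, and $y_n\in X_i$ for large $n$.

Put $O=\mathbb R^N\setminus(Y_i\setminus X_i)$ and $Z=\hat\sigma_i\setminus\hat\sigma_{i-1}$. By excision, $V_i/V_{i-1}$ computes the cohomology of the pair $(B\times O,(B\times O)\setminus Z)$.

Fix $y_0\in X_i$, and choose $T\subset\operatorname{supp}y_0$ with $|T|=c(T)=i$. For each $\psi\in T$ take a bump function $\rho_\psi$ around $\psi$ that vanishes on the rest of $\operatorname{supp}y_0$. Put
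$$\Phi(b,y)=\Bigl(\int\rho_\psi\,\phi_{f_b}\,dy\Bigr)_{\psi\in T}\in\mathbb R^{di}.$$
For each $q\in Q$, this affine function of $a$ is surjective when $y=y_0$. It is therefore surjective for all $y\in X_i$ near $y_0$. Its zero set contains the subspace $\phi_f|_{\operatorname{supp}y}=0$. Both have codimension $di$, so they coincide.

Since $X_i$ is locally compact and semialgebraic, a local retraction extends $\Phi$ to a neighbourhood $O'$ of $y_0$ in $O$. Then $(\Phi,q,y)$ is the projection of an affine bundle over $\mathbb R^{di}\times Q\times O'$. Consequently
$$(\Phi,y):\bigl(B\times O',\ (B\times O')\setminus Z\bigr)\to\bigl(\mathbb R^{di}\times O',\ (\mathbb R^{di}\times O')\setminus(0\times X_i(U))\bigr)$$
is a weak equivalence of pairs.

The same holds for $B'$, and over every open subset of $O'$. So the map from the pair for $B'$ to the pair for $B$ is an equivalence in cohomology locally over $O$. The Mayer–Vietoris argument finishes the proof. $\Box$

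The proof also gives the Thom isomorphism, with twisted coefficients:
$$H^n(V_i/V_{i-1})\cong\bar H_{di-n}(X_i(U);\pm\Bbbk).\tag{1.3.2}$$

The curves $(1-q)f_0+qf_1$ make $\Gamma\times\mathcal K\times[0,1]$ an $I$-ample family. Its two ends project to $\Gamma$ and to $\mathcal K$. By the lemma, Vassiliev's filtered complex is therefore equivalent to $V_*(\mathcal K,\mathbb R)$. From now on $V_i(U)=V_i(\mathcal K,U)$.

### 1.4. Knots with holes

As in [S1], fix a monotone sequence of open intervals $J_0,J_1,\ldots\subset(0,1)$ with disjoint closures. For a finite set $S$ of indices put $U_S=\mathbb R\setminus\bigcup_{s\in S}J_s$. Let $E(U)\subset\mathcal K$ be the open set of curves with no singular pair in $U^2$.

**Proposition 1.4.1.** *Let $S\ne\varnothing$. Then $H^nV_i(U_S)=0$ for $n>i(d-1)$, and restriction $H^nV_i(U_S)\to H^n(E(U_S))$ is bijective for $n\le i(d-1)$.* $\Box$

**Proof of Proposition 1.4.1:** Let $P$ be the set of left ends of the bounded components of $U_S$. The first two steps replace $U_S$ by the finite set $P$.

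**1)** *The inclusion $V_i(P)\subset V_i(U_S)$ is a quasi-isomorphism.*

By Lemma 1.3.1 we may use a finite-dimensional ample family. Consider the part of $\hat\sigma_i\setminus\hat\sigma_{i-1}$ where the support has $j\ge1$ vertices outside $P$. We must show that its Borel–Moore homology vanishes.

Filter it by $j$, which is lower semicontinuous. Each layer is a topological disjoint union indexed by combinatorial types of configurations. Each piece is an affine bundle over the product of a space of weights and the space of positions of the $j$ vertices.

Now $U_S\setminus P$ is a disjoint union of half-open intervals, counting the two closed rays among them. Increasing $m$-tuples in a half-open interval form a space homeomorphic to $[0,\infty)\times\mathbb R^{m-1}$. So every piece is a product with $[0,\infty)$, and its Borel–Moore homology is zero.

**2)** *The inclusion $E(U_S)\subset E(P)$ is a weak equivalence.*

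Obtain $U'\subset U_S$ by shortening the bounded components towards $P$ and the rays towards infinity. There is a compactly supported isotopy $h_u$ of $\mathbb R$ that maps each of $U_S$ and $U'$ into itself and satisfies $h_1(U_S)\subset U'$. Then $f\mapsto f\circ h_1$ is a homotopy inverse to $E(U_S)\subset E(U')$. Finally, $E(P)$ is an increasing union of open sets $E(U')$.

**3)** *The proposition holds for $P$.*

Enlarge $I$ so that $I\ge2|P|$. Choose a finite-dimensional ample $B\subset\mathcal K$ that surjects onto the $1$-jets at $P$. Then $B\cap E(P)\to E(P)$ is a homotopy equivalence.

Stratify $B\setminus E(P)$ by the set of singular pairs in $P^2$. Over each stratum, $\hat\sigma_I$ is the product with a closed orthant of positive dimension, so it has no Borel–Moore homology. Hence restriction gives $H^*V_I(P)\cong H^*(E(P))$.

The layer $\hat\sigma_i\setminus\hat\sigma_{i-1}$ is a disjoint union of spaces $\mathbb R^{\omega-di}\times F$, one for each configuration of complexity $i$ on $P$. Here $F$ is the union of the open orthants $\mathbb R_{>0}^T$ over the graphs $T$ generating the configuration. Its cellular complex is a tensor product of complexes of connected graphs, shifted by the number of asterisks.

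By [V2], the complex of connected graphs on $m$ vertices has free homology concentrated at $m-1$ edges. So $\bar H_*(F)$ is concentrated in degree $i$, and $H^*(V_i(P)/V_{i-1}(P))$ in degree $i(d-1)$. Since $d-1\ge2$, different layers do not cancel, and the assertion follows. $\Box$

Let $S\mapsto M(S)$ be a contravariant diagram of complexes on nonempty finite sets of indices. Write $\check CM$ for the total Čech complex $\bigoplus_SM(S)$, in which the degrees of $M(S)$ are lowered by $|S|-1$.

**Proposition 1.4.2.** *The natural map $\check CV_i(U_S)\to V_i(\mathbb R)$ is a quasi-isomorphism.* $\Box$

**Proof of Proposition 1.4.2:** Let $m\ge2i$. A support of complexity $\le i$ has at most $2i$ vertices, so it misses one of $J_0,\dots,J_m$. Thus the closed sets $\hat\sigma_i(U_{\{s\}})$, $s\le m$, cover $\hat\sigma_i(\mathbb R)$. Their intersections are the sets $\hat\sigma_i(U_S)$.

Mayer–Vietoris for closed supports proves the assertion with $S$ restricted to subsets of $\{0,\dots,m\}$. Now take the union over $m$. $\Box$

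### 1.5. The comparison theorem

Sinha's space $K^n$ is a compactification of the space of $n$ distinct points in a cube, each with a unit vector. Its cohomology lies in degrees divisible by $d-1$. We use two facts from [S1, §§5–6], also recalled in [Mo, §§2.1–2.2].

- **(a)** The diagram of knots with holes is connected to the diagram $S\mapsto K^{|S|-1}$ by natural objectwise weak equivalences.
- **(b)** For a simplicial cochain complex $A_\bullet$, the natural map $\check CA_{|S|-1}\to\operatorname{Tot}A$ is a quasi-isomorphism. This follows from the cofinality of $S\mapsto[|S|-1]$ for each finite number of holes, by passing to the union.

In (a), the knots lie in a cube and have fixed ends. The curves of $E(U_S)$ satisfying these conditions form a subdiagram that maps both to ours and to Sinha's. Evaluation at $P$ identifies all three, up to weak equivalence, with configurations carrying unit vectors. So (a) applies to $E(U_S)$.

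**Theorem 1.5.1.** *For $d\ge3$ and any $\Bbbk$, there are quasi-isomorphisms $V_i(\mathbb R)\simeq\operatorname{Tot}\tau_{\le i(d-1)}C^*(K^\bullet)$ compatible with the inclusions in $i$. They induce*
$${}^V\!E_r^{-i,\;id-j}\cong{}^S\!E_{r(d-1)+1}^{-j,\;i(d-1)},\qquad r\ge1,$$
*compatibly with the differentials.* $\Box$

**Proof of Theorem 1.5.1:** Write $\tau_i=\tau_{\le i(d-1)}$, and consider
$$V_i(\mathbb R)\leftarrow\check CV_i(U_S)\leftarrow\check C\tau_iV_i(U_S)\to\check C\tau_iC(E(U_S)\times0)\leftarrow\check C\tau_iC^*(E(U_S)).$$
The first arrow is a quasi-isomorphism by Proposition 1.4.2, and the next two by Proposition 1.4.1. The last is the cross product with a fixed cocycle generating $H^N(\mathbb R^N,\mathbb R^N\setminus0)$. By (a) and (b), the right end is equivalent to $\operatorname{Tot}\tau_iC^*(K^\bullet)$.

All arrows commute with the inclusions in $i$. They also commute with enlarging $I$ and $N$, since in that case the shear of Lemma 1.2.2 can be chosen independent of $b$ and $U$, and fixing the zero measure. This proves the first assertion.

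Let $F_s$ be the filtration of $\operatorname{Tot}C^*(K^\bullet)$ by simplicial degree, and let $\partial$ be the total differential. In total degree $n$,
$$\operatorname{Tot}\tau_{\le t}C^*(K^\bullet)=\{x\in F_{t-n}:\ \partial x\in F_{t-n-1}\}.$$
This is the décalage of $F$. By [De, 1.3.4], its $m$-th term and differential are the $(m+1)$-st ones of $F$, for $m\ge1$.

Up to quasi-isomorphism this filtration jumps only at multiples of $d-1$. Keeping only those steps turns the term $m=r(d-1)$ into the term $r$. $\Box$

## 2. Multiplication and comultiplication

### 2.1. The multiplicativity conjectures

**Theorem 2.1.1.** *Vassiliev's spectral sequence has a product for which the differentials are derivations. Over a field it also has a coproduct for which they are coderivations. On $E_1$ these are the shuffling and the cutting of diagrams, dual to the operations of* [T1, §2.2]. *Under the linking map they become the cup product and the coproduct given by concatenation of knots. In particular, the latter two respect Vassiliev's filtration.* $\Box$

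**Proof of Theorem 2.1.1:** *The product.* Put
$$Z_m=\bigcup_{a+b=m}\hat\sigma_a\times_{\mathcal K}\hat\sigma_b\subset\mathcal K\times\mathbb R^{2N}.$$
The relative cup product pairs Vassiliev's sequence with itself into the spectral sequence of $C(Z_*)$, and satisfies the Leibniz rule.

Addition of measures maps $Z_m$ to $\hat\sigma_m$, because complexity is subadditive. It is proper, because mass is additive. Lemma 1.2.2 now gives the product. Over the space of knots all measures vanish, so there it is the cup product.

To compute it on $E_1$, use (1.3.2). On the open set $W\subset X_a\times X_b$ where complexities add, the two systems of equations are independent, so the Thom classes multiply. The product is therefore the direct image under the proper map $W\to X_{a+b}$.

A diagram is a cell on which the combinatorial type of the support is fixed. In a product of two cells, the locus where two vertices coincide has smaller dimension. The rest maps homeomorphically, component by component, onto the cells of all the shuffles.

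*The coproduct.* Take $e$ as the first coordinate direction. Choose an increasing diffeomorphism $u:\mathbb R\to(-\infty,0)$ with $u(t)=t$ for $t\ll0$ and $u(t)=-1/t$ for $t\gg0$. Put $H(x_1,x')=(u(x_1),u'(x_1)x')$.

Define $f\#g$ to be $H\circ f\circ u^{-1}$ on $(-\infty,0)$, and use the mirror formula for $g$ on $(0,\infty)$. At $0$ both halves tend to the origin with velocity $e$. This gives a continuous concatenation $\mathcal K\times\mathcal K\to\mathcal K$.

The two halves lie in disjoint half-spaces, so the singular pairs of $f\#g$ are those of $f$ together with those of $g$. Hence the pullback of $\hat\sigma_m$ is homeomorphic over $\mathcal K\times\mathcal K$ to $\bigcup_{a+b=m}\hat\sigma_a\times\hat\sigma_b$. Lemma 1.2.2 and the Künneth formula give a morphism of spectral sequences $E_r\to E_r\otimes E_r$.

Under (1.3.2), it is restriction to the open set of supports with no vertex at $0$ and no edge over $0$. It therefore sends a diagram to the sum of its cuts. $\Box$

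## 3. The case $d=3$ modulo $2$

### 3.1. Divided squares of boundaries

In this subsection $K^\bullet$ is any cosimplicial space and $\Bbbk=\mathbb F_2$. The term $E_2^{-s,t}=\pi_sH^t(K^\bullet)$ is the homotopy of a simplicial commutative algebra. For $s\ge2$ it therefore has a natural *divided square*
$$\gamma:E_2^{-s,t}\to E_2^{-2s,2t}.$$
This is the shuffle square, with one term retained from each pair of complementary shuffles; see [Dw]. Let $B_r\subset E_2$ consist of the classes that become zero in $E_{r+1}$.

**Lemma 3.1.1.** *If $\delta\in B_r\cap E_2^{-s,t}$ and $2\le r<s$, then $\gamma\delta\in B_{2r}$.* $\Box$

**Proof of Lemma 3.1.1:** Let $D$ be the bicomplex with basis $b_s,\dots,b_{s+r-1},a_{s+1},\dots,a_{s+r}$, where the index is the column and $b_s$ lies in row $t$. Its nonzero differentials are
$$\partial_ha_{j+1}=b_j,\qquad\partial_va_j=b_j\quad(j<s+r).$$
Its total complex is acyclic. Its vertical cohomology $H$ has basis $a=a_{s+r}$ and $b=b_s$.

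By Dold–Kan, regard $D$ as a simplicial cochain complex. The hypothesis gives a map $D\to C^*(K^\bullet)$ that sends the class of $b$ to $\delta$.

Let $W$ be the standard free resolution of $\mathbb F_2$ over the group $\Sigma_2$, with generators $w_j$ of degree $-j$. Put $\mathbb P(D)=W\otimes_{\Sigma_2}(D\otimes D)$ in each simplicial degree. Steenrod's cup-$j$ products map $\mathbb P(D)$ to $C^*(K^\bullet)$, and this sends $\gamma b$ to $\gamma\delta$. So it suffices to work in $\mathbb P(D)$.

By Eilenberg–Zilber, $\operatorname{Tot}\mathbb P(D)$ is acyclic. It occupies only the columns from $s$ to $2(s+r)$. Its term $E_2$ is the sum of the finite-dimensional space $\pi_*\operatorname{Sym}^2H$ and the lines spanned by
$$Q_ja=w_j\otimes a\otimes a\ \ (\text{column }s+r),\qquad Q_jb=w_j\otimes b\otimes b\ \ (\text{column }s),\qquad j\ge1.$$
In very negative total degrees only these lines remain. Acyclicity then forces $Q_jb\in B_r$ for large $j$. The chain map $w_j\mapsto w_{j-1}$ shows that $Q_jb\in B_r$ for all $j\ge1$.

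Now let $D_0\subset D$ be spanned by $b$. The term $E_2$ for $\mathbb P(D_0)$ lies in the union of row $2t$ and column $s$. There the only possible differential on $\gamma b$ is $d_s$, with values in the line of $Q_{s-1}b$. In $\mathbb P(D)$ this line has already disappeared, since $r<s$.

So $\gamma b$ is a permanent cycle in $\mathbb P(D)$, and by acyclicity it is a boundary. It lies in column $2s$, so a differential reaching it has length at most $2r$. $\Box$

### 3.2. The spectral sequence degenerates at no term

We use the following from [MS], for $d=3$ and coefficients $\mathbb F_2$.

- In Sinha's homology sequence for long knots, $E^2_{-6,8}=E^3_{-6,8}$ is one-dimensional, and its generator $x$ satisfies $d^3x\ne0$.
- The homology sequence of the Kontsevich operad maps to this one, surjectively on $E^2$. On $E^1$ the map is Tourtchine's inclusion $CBD\to CB_*D$.

**Theorem 3.2.1.** *For $d=3$ and $\Bbbk=\mathbb F_2$, the sequences of Vassiliev and Sinha both have nonzero differentials of arbitrarily large length.* $\Box$

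**Proof of Theorem 3.2.1:** The spectral sequence of a multiplicative operad is multiplicative for the Hochschild cup product. It is commutative from $E^2$ on [T1, Theorem 3.2.4]. So $d^r(z^2)=0$ for all $z\in E^r$. Applying this to a lift of $x$, we see that $x^m$, $m=2^k$, survives to $E^{k+2}$. It remains to show that $x^m$ is not a permanent cycle.

The class $\delta$ dual to $x$ lies in $B_3$ and in column $6$. By Lemma 3.1.1 and induction, $\gamma^k\delta\in B_{3m}$. Boundaries annihilate permanent cycles, so it suffices to prove that $\langle\gamma^k\delta,x^m\rangle=1$.

The differential Hopf algebra $CB_*D^{odd}(\mathbb Z)$ has a quasi-isomorphic, $\mathbb Z$-free quotient $CB_0D$ [T1, Theorem 1.4.2 and (2.2.7)]. In the bigrading by complexity and number of points, this quotient vanishes in complexity $1$, and in complexity $2$ it occupies only $(2,4)$ [T1, §2.9]. Our classes have bidegree $(4,6)$.

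Lift representatives of $\delta$ and $x$ to integral elements $\tilde\delta\in(CB_0D)^*$ and $\tilde x\in CB_0D$. For reasons of bidegree $\tilde\delta$ is primitive. All its degrees are even, so
$$\langle\tilde\delta^{\,m},\tilde x^m\rangle=m!\,\langle\tilde\delta,\tilde x\rangle^m.$$
On the torsion-free complex $(CB_*D)^*$, the divided square of such an even element is half its square. Hence $\gamma^k\delta$ is represented by the reduction of $\tilde\delta^{\,m}/2^{m-1}$. Both $m!/2^{m-1}$ and $\langle\tilde\delta,\tilde x\rangle$ are odd, so the pairing equals $1$.

Theorem 1.5.1 transfers the conclusion to Vassiliev's sequence. $\Box$

## 4. The case $d=3$ modulo an odd prime

Let $\mathcal A_n$ be the abelian group of diagrams with $n$ chords modulo the four-term and one-term relations. A bar denotes reversal of the line. Fix an odd prime $p$, and put $q=p^3$.

### 4.1. A Lie algebra graded by $\mathbb F_q$

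For each pair $\alpha,\beta\in\mathbb F_q$ independent over $\mathbb F_p$, introduce a variable $N(\alpha,\beta)$. Call $\alpha,\beta,-\alpha-\beta$ its three *labels*. Identify variables up to sign so that $N$ is antisymmetric in these labels. For dependent pairs put $N(\alpha,\beta)=0$. Throughout, $\delta=-\alpha-\beta-\gamma$.

Let $R$ be the polynomial ring over $\mathbb F_q$ in these variables, modulo all the elements
$$N(\alpha,\beta)N(\gamma,\delta)+N(\beta,\gamma)N(\alpha,\delta)+N(\gamma,\alpha)N(\beta,\delta).\tag{4.1.1}$$
On the free $R$-module $\mathfrak g_0$ with basis $e_\alpha$, $\alpha\in\mathbb F_q$, put
$$[e_\alpha,e_\beta]_0=N(\alpha,\beta)e_{\alpha+\beta},\qquad\langle e_\alpha,e_{-\alpha}\rangle=1,$$
with all other scalar products zero. The Jacobi identity is (4.1.1), and the form is invariant by the antisymmetry of $N$.

The formula $\xi e_\alpha=\alpha e_\alpha$ defines a skew derivation. Form the double extension $\mathfrak g=R\xi\oplus\mathfrak g_0\oplus Rz$, where $z$ is central and
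$$[\xi,v]=\xi v,\qquad[v,w]=[v,w]_0+\langle\xi v,w\rangle z\qquad(v,w\in\mathfrak g_0).$$
Declare $\xi$ and $z$ isotropic and orthogonal to $\mathfrak g_0$, with $\langle\xi,z\rangle=1$. Then $\mathfrak g$ is a Lie algebra, free of finite rank over $R$, with a unimodular invariant form.

Put
$$M(\alpha,\beta,\gamma)=N(\alpha,\beta)\,N(\gamma,\delta)\,N(-\beta,-\gamma)\,N(-\delta,-\alpha),$$
$$\det(\alpha,\beta,\gamma)=\begin{vmatrix}\alpha&\beta&\gamma\\ \alpha^p&\beta^p&\gamma^p\\ \alpha^{p^2}&\beta^{p^2}&\gamma^{p^2}\end{vmatrix}.$$
The determinant is alternating and trilinear over $\mathbb F_p$.

**Lemma 4.1.2.** *There is an $\mathbb F_q$-linear map $\Lambda:R\to\mathbb F_q$ with $\Lambda(M(\alpha,\beta,\gamma))=\det(\alpha,\beta,\gamma)$ for all $\alpha,\beta,\gamma$.* $\Box$

**Proof of Lemma 4.1.2:** Call $\pm M(\alpha,\beta,\gamma)$ *tetrahedral* if $\alpha,\beta,\gamma$ are independent over $\mathbb F_p$. Its twelve labels are then distinct, since $p$ is odd. Joining opposite labels arranges its four factors as the vertices of a tetrahedron.

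So the monomial determines $(\alpha,\beta,\gamma)$ up to a symmetry of the tetrahedron. These symmetries are generated by a $4$-cycle and a $3$-cycle:
$$(\alpha,\beta,\gamma)\mapsto(-\beta,-\gamma,-\delta),\qquad(\alpha,\beta,\gamma)\mapsto(\beta,-\alpha-\beta,-\delta).$$
Both preserve $M$ and $\det$. We may therefore define $\Lambda$ on the polynomial ring by the required formula on tetrahedral monomials, and by zero on all other monomials. For dependent triples both sides of the formula vanish.

It remains to show that $\Lambda$ kills the product of (4.1.1) with any quadratic monomial $Q$. This is clear unless one of the three terms is tetrahedral. The expression (4.1.1) is antisymmetric in $\alpha,\beta,\gamma,\delta$, so after permuting them we may assume $Q=N(-\beta,-\gamma)N(-\delta,-\alpha)$. The product is then
$$M(\alpha,\beta,\gamma)+N(\beta,\gamma)N(\alpha,\delta)\,Q+M(\alpha,\gamma,\beta).$$
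The middle term contains the label $\beta+\gamma$ twice, so it is not tetrahedral. The determinants of the other two terms cancel. $\Box$

### 4.2. Chord diagrams detect orientation

**Theorem 4.2.1.** *For $n=3p^3-p^2-p-2$, reversal is not the identity on $\mathcal A_n\otimes\mathbb F_p$.* $\Box$

**Proof of Theorem 4.2.1:** First impose only the four-term relations. The usual construction [BN] works over any commutative ring. It gives a weight system $w$ with values in $U(\mathfrak g)$, which extends to Jacobi diagrams by the STU relation. We have $w(\bar D)=S(w(D))$, where $S$ is the antipode of $U(\mathfrak g)$.

Take the tetrahedron of Lemma 4.1.2. On its edges $\alpha,\beta,\gamma$ place respectively
$$q-2,\qquad q-1-p,\qquad q-1-p^2$$
legs, and attach them to the line in any order. The resulting Jacobi diagram $D$ has degree $n$ and an odd number $h=n-2$ of legs.

Since $\mathfrak g$ is free over $R$, the Poincaré–Birkhoff–Witt theorem holds. So $w(D)$ has a symbol in $\operatorname{Sym}^h\mathfrak g$, where $S$ acts by $-1$. Evaluate this symbol by the algebra homomorphism determined by $v\mapsto\langle v,\xi\rangle$.

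Each leg then inserts $\pm\operatorname{ad}\xi$ in its edge. An edge carrying $\xi$ at one end carries the central element $z$ at the other, and contributes nothing. The value is therefore
$$\pm\sum_{\alpha,\beta,\gamma\in\mathbb F_q}\alpha^{q-2}\beta^{q-1-p}\gamma^{q-1-p^2}M(\alpha,\beta,\gamma).$$
Apply $\Lambda$. For $m>0$, the sum $\sum_{\alpha\in\mathbb F_q}\alpha^m$ equals $-1$ if $q-1$ divides $m$, and $0$ otherwise. Only the term $\alpha\beta^p\gamma^{p^2}$ of the determinant contributes, and the result is $\pm1$. Since $p$ is odd, $w(D-\bar D)\ne0$.

To impose the one-term relations, let $\theta$ be the diagram with one chord. Use the standard projection
$$C\mapsto\sum_{C'\subset C}(-\theta)^{\,n-|C'|}\,C',$$
where $C'$ runs over the subsets of chords. It kills diagrams with an isolated chord. It fixes $D$ and $\bar D$, because they are primitive and the coefficients of their STU expansions sum to zero. Hence $D\ne\bar D$ in $\mathcal A_n\otimes\mathbb F_p$. $\Box$

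For $p=3$ the degree is $n=67$.

### 4.3. Relation with the degeneration conjecture

For $d=3$, the group ${}^V\!E_1^{-n,n}$ is the module $\operatorname{Hom}(\mathcal A_n,\Bbbk)$ of weight systems. The surviving ones are the symbols of knot invariants of order $\le n$ [V1, BL]. So degeneration on the diagonal means that every weight system is a symbol.

**Proposition 4.3.1.** *If every $\mathbb F_p$-valued weight system is a symbol, then no group $\mathcal A_n$ has $p$-torsion.* $\Box$

**Proof of Proposition 4.3.1:** We claim that a $\mathbb Z/p^k$-valued invariant $v$ of order $\le n$ lifts to a $\mathbb Z/p^{k+1}$-valued invariant of order $\le n$.

Choose a set-theoretic section $s:\mathbb Z/p^k\to\mathbb Z/p^{k+1}$. The difference operator is nilpotent on such functions. So $s(x)$ is a combination of binomial coefficients $\binom xl$ with $l\le L$, for some $L$.

On the cube of resolutions of any singular knot, $v$ is the reduction of an integer polynomial of degree $\le n$. Hence the lift $\tilde v=s\circ v$ has order at most $nL$.

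If $\tilde v$ has order $m>n$, its symbol takes values in $p^k\mathbb Z/p^{k+1}\mathbb Z\cong\mathbb F_p$. By hypothesis it is the symbol of an invariant with values in this subgroup. Subtracting that invariant gives a lift of smaller order. Repeating this proves the claim.

It follows that every homomorphism $\mathcal A_n\to\mathbb F_p$ lifts to $\mathbb Z/p^k$ for all $k$. This is impossible if the finitely generated group $\mathcal A_n$ has a nontrivial cyclic summand of $p$-power order. $\Box$

**Corollary 4.3.2.** *Let $d=3$. At least one of the following holds.*

1. *A rational finite type invariant distinguishes some knot from its inverse.*
2. *For every odd prime $p$, the group $\mathcal A_{3p^3-p^2-p-2}$ has $p$-torsion, and Vassiliev's sequence over $\mathbb F_p$ has a nonzero differential starting on the diagonal.* $\Box$

**Proof of Corollary 4.3.2:** Suppose (1) fails. Every rational weight system is a symbol [K], so reversal is the identity on $\mathcal A_n\otimes\mathbb Q$. The element $D-\bar D$ of Theorem 4.2.1 then has finite order. It is nonzero modulo $p$, so its order is divisible by $p$. Proposition 4.3.1 gives the differential. $\Box$

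## References

[ALV] G. Arone, P. Lambrechts, I. Volić, *Calculus of functors, operad formality, and rational homology of embedding spaces*, Acta Math. 199 (2007).

[BH] P. Boavida de Brito, G. Horel, *Galois symmetries of knot spaces*, arXiv:2002.01470.

[BL] J. Birman, X.-S. Lin, *Knot polynomials and Vassiliev's invariants*, Invent. Math. 111 (1993).

[BN] D. Bar-Natan, *On the Vassiliev knot invariants*, Topology 34 (1995).

[De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[Dw] W. Dwyer, *Higher divided squares in second-quadrant spectral sequences*, Trans. AMS 260 (1980).

[FM] W. Fulton, R. MacPherson, *Categorical framework for the study of singular spaces*, Mem. AMS 243 (1981).

[K] M. Kontsevich, *Vassiliev's knot invariants*, Adv. Sov. Math. 16, part 2 (1993).

[Ku] G. Kuperberg, *Odd Vassiliev invariants vanish at four loops*, arXiv:2608.11334.

[LTV] P. Lambrechts, V. Turchin, I. Volić, *The rational homology of spaces of long knots in codimension $>2$*, arXiv:math/0703649.

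[Mo] S. Moriya, *Embedding calculus and Vassiliev spectral sequence*, arXiv:2509.23766.

[MO] D. Moskovich, T. Ohtsuki, *Vanishing of 3-loop Jacobi diagrams of odd degree*, J. Combin. Theory Ser. A 114 (2007).

[MR] A. Medina, P. Revoy, *Algèbres de Lie et produit scalaire invariant*, Ann. Sci. ÉNS 18 (1985).

[MS] A. Marino, P. Salvatore, *Non collapse of the Sinha spectral sequence for knots in $\mathbb R^3$*, arXiv:2504.16785.

[S1] D. Sinha, *The topology of spaces of knots: cosimplicial models*, arXiv:math/0202287.

[S2] D. Sinha, *Operads and knot spaces*, J. Amer. Math. Soc. 19 (2006).

[T1] V. Tourtchine, *Sur l'homologie des espaces de nœuds non-compacts*, arXiv:math/0010017.

[T2] V. Tourtchine, *On the other side of the bialgebra of chord diagrams*, arXiv:math/0411436.

[Tu] J. Turner, *Operations and spectral sequences I*, Trans. AMS 350 (1998).

[V1] V. Vassiliev, *Cohomology of knot spaces*, in: Theory of Singularities and its Applications, AMS, 1990.

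[V2] V. Vassiliev, *Complexes of connected graphs*, in: The Gelfand Mathematical Seminars 1990–1992, Birkhäuser, 1993.

[V3] V. Vassiliev, *Topology of two-connected graphs and homology of spaces of knots*, arXiv:math/9707212.
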